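\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\sT}{{\sf T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Ks}{\mathcal{K}_{\rm sym}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\MP}{{\sf MP}_\alpha}
\newcommand{\av}[1]{\|#1\|_{\rm av}}
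\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}

\title{The storage capacity of Hopfield networks\\ with optimal symmetric couplings:\\
A sharp threshold and the asymptotics of the maximum margin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Hopfield network stores binary patterns as strict local minima of a quadratic energy. If the couplings are chosen optimally, a network of $n$ neurons is known to store between $n$ and $2n$ random patterns, to leading order. The upper bound is the capacity of a single perceptron. It ignores the symmetry of the coupling matrix, which ties together the classification problems solved by the different neurons.

We determine the capacity. For $p$ independent uniform patterns with $p/n\to\alpha$, storage has a sharp threshold at
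$\alpha_c=1/(2\Phi(-a_*))\approx 1.6318$, where $a_*$ is the positive solution of $a\Phi(a)=\phi(a)$, and $\phi,\Phi$ are the Gaussian density and distribution function. This answers a question of Hillar, Sohl-Dickstein and Koepsell. We also obtain $(i)$~an explicit formula for the limiting maximum margin at every $\alpha$, which is the counterpart of Gardner's formula for symmetric fully connected networks, and $(ii)$~the phase transition for the existence of the Ising pseudolikelihood estimator under uniform samples. The proof replaces the random problem by a convex program on a Hilbert space, which we solve exactly.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

A Hopfield network \cite{Hop82} on $n$ neurons is specified by a matrix $J$ in the space $\cJ_n$ of symmetric $n\times n$ matrices with zero diagonal, and by thresholds $\theta\in\R^n$. Its dynamics flips one coordinate of the state $\sigma\in\{\pm1\}^n$ at a time so as to decrease the energy $-\frac12\ip{\sigma}{J\sigma}+\ip{\theta}{\sigma}$. A pattern is \emph{stored} if it is a strict local minimum of the energy.

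Collect $p$ patterns as the columns of a matrix $\Xi\in\{\pm1\}^{n\times p}$. They are all stored if and only if the $np$ \emph{stabilities}
\begin{equation}\label{eq:stab}
\Delta_{i\mu}(J,\theta):=\Xi_{i\mu}\big((J\Xi)_{i\mu}-\theta_i\big),\qquad i\le n,\ \mu\le p,
\end{equation}
are positive. The most basic question about the model is how many random patterns can be stored in this sense by \emph{some} choice of $(J,\theta)$. The answer bounds the performance of every learning rule, and it is attained by linear programming.

Two bounds have been available since the 1980s. The pseudo-inverse rule \cite{PGD86,KS87} stores $\alpha n$ random patterns for every $\alpha<1$. In the other direction, the constraints with a given $i$ say that the row $J_i$ linearly separates $p$ randomly labeled points, so Cover's theorem \cite{Cov65} excludes $\alpha>2$. If $J$ is not required to be symmetric, the rows can be chosen separately. This is the problem solved by Gardner \cite{Gar88}. Symmetry, however, is what gives the network an energy function and makes its dynamics converge.

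Gardner, Gutfreund and Yekutieli \cite{GGY89} took up the symmetry constraint in 1989. Their statistical mechanics calculation concerns strongly diluted networks, with about $\log n$ connections per neuron, and they studied fully connected networks by simulation. Hillar, Sohl-Dickstein and Koepsell \cite{HSK12} state the determination of the exact capacity as an open problem. Their experiments place it between $1.5$ and $1.7$ patterns per neuron. We know of no rigorous improvement on the interval $[1,2]$, and of no conjectured exact value.

Our starting point is an idea from the analysis of max-margin classification by Montanari, Ruan, Sohn and Yan \cite{MRSY19}. They describe the limit of a random max-margin problem as a convex program on an infinite-dimensional $L^2$ space, and use convexity in place of a direct study of fixed point equations. They reach this program through Gordon's inequality. That route is not available for \eqref{eq:stab}, where a single matrix $\Xi$ supplies both the covariates and the labels of $n$ coupled classifiers. We show that a limiting program nevertheless exists, on a larger space, and that it can be solved.

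\subsection{Overview of results}

Throughout, the entries of $\Xi$ are independent uniform signs, and
\begin{equation}\label{eq:regime}
n,p\to\infty,\qquad p/n\to\alpha\in(0,\infty).
\end{equation}
We obtain the following results.
\begin{description}
\item[The capacity.] With high probability, the patterns can be stored if $\alpha<\alpha_c$ and cannot be stored if $\alpha>\alpha_c$, where $\alpha_c\approx1.6318$ is explicit. Storage is exact: no bit of any pattern is allowed to be unstable.

\item[The maximum margin.] The usual measure of the robustness of storage \cite{KM87,Gar88} is the smallest stability, normalized by the length of the corresponding row. Its optimal value is
\begin{equation}\label{eq:kn}
\kappa_n(\Xi):=\sup\big\{\kappa\ge0:\ \exists J\in\cJ_n\text{ with no zero row},\ \Delta_{i\mu}(J,0)\ge\kappa\|J_i\|_2\ \ \forall i,\mu\big\},
\end{equation}
with $\sup\emptyset=0$. We prove that $\kappa_n(\Xi)$ converges in probability to an explicit limit $\kappa^*(\alpha)$.

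\item[Pseudolikelihood estimation.] The same constant $\alpha_c$ is the number of uniform samples per spin above which the joint pseudolikelihood estimator of an Ising model exists.

\item[Technical innovation.] The limiting program lives on a Hilbert space with two descriptions. In one, positivity of the stabilities is positivity of a function of Gaussian variables. In the other, multiplication by $\Xi$ and transposition are simple operations on words. We prove two inequalities on this space that take over the role of Gordon's comparison. We also give a procedure that turns an approximate solution into an exact one while preserving symmetry.
\end{description}

Section \ref{sec:capacity} states the capacity theorem, and Section \ref{sec:related} discusses related work. The formula for the margin is in Section \ref{sec:main}. Section \ref{sec:proofs} proves both theorems from a few intermediate statements, which are established in the appendices.

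\section{Storage capacity and pseudolikelihood estimation}\label{sec:capacity}

Let $\phi$ and $\Phi$ be the standard Gaussian density and distribution function. The function $a\mapsto\phi(a)-a\Phi(a)$ is strictly decreasing on $[0,\infty)$ and has a unique zero $a_*\approx0.50605$ there. Set
\begin{equation}\label{eq:alphac}
\alpha_c:=\frac{1}{2\Phi(-a_*)}\approx1.6318 .
\end{equation}

\begin{theorem}\label{thm:capacity}
In the limit \eqref{eq:regime}, the following hold with probability tending to one.
\begin{enumerate}
\item[$(a)$] If $\alpha<\alpha_c$, there is $J\in\cJ_n$ such that $\Delta_{i\mu}(J,0)>0$ for all $i,\mu$.
\item[$(b)$] If $\alpha>\alpha_c$, the only $(J,\theta)\in\cJ_n\times\R^n$ such that $\Delta_{i\mu}(J,\theta)\ge0$ for all $i,\mu$ is $(0,0)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The problem in \cite{HSK12} is stated for states in $\{0,1\}^n$, with thresholds, and for patterns sampled without replacement. An affine change of variables identifies the two families of energies, and independent patterns are distinct with high probability. The pattern capacity of \cite{HSK12} is therefore $\alpha_c$. Theorem \ref{thm:capacity} also shows that thresholds do not increase it.
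\end{remark}

Now regard the columns of $\Xi$ as samples to which an Ising model is fitted by minimizing
\begin{equation}\label{eq:PL}
\sum_{i\le n}\sum_{\mu\le p}\ell\big(\Delta_{i\mu}(J,\theta)\big)\qquad\text{over }\cJ_n\times\R^n .
\end{equation}
The choice $\ell(t)=\log(1+e^{-2t})$ gives Besag's pseudolikelihood \cite{Bes75}, and $\ell(t)=e^{-t}$ gives the probability flow objective used in \cite{HSK12}. The next statement is an analogue, for uniform samples, of the phase transition of Cand\`es and Sur for logistic regression \cite{CS20}.

\begin{corollary}
Let $\ell$ be continuous, nonnegative and strictly decreasing, with $\ell(-\infty)=\infty$. With probability tending to one, \eqref{eq:PL} has no minimizer if $\alpha<\alpha_c$, and has a minimizer if $\alpha>\alpha_c$.
\end{corollary}
\begin{proof}
If $\alpha<\alpha_c$, adding the matrix of Theorem \ref{thm:capacity}$(a)$ to any candidate decreases the objective. If $\alpha>\alpha_c$, then by compactness $\min_{i,\mu}\Delta_{i\mu}$ is bounded above by a negative number on the unit sphere of $\cJ_n\times\R^n$. The objective is thus coercive.
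\end{proof}

\section{Further related work}\label{sec:related}

\paragraph{Fixed learning rules.} Most of the literature on Hopfield networks fixes the couplings in advance. Hebb's rule stores order $n/\log n$ patterns exactly \cite{MPRV87}. The well known value $0.138$ of \cite{AGS87} refers to the same rule when a small fraction of errors is tolerated. These results concern a different question from ours, in which $J$ is optimized.

\paragraph{Optimal couplings and max-margin classification.} Gardner's formula for one neuron was proved by Shcherbina and Tirozzi \cite{ST03}. Stojnic \cite{Sto13} derived the capacity from Gordon's inequality \cite{Gor88}, whose two-sided form for convex problems is given in \cite{TOH15}. The paper \cite{MRSY19} treats one classifier with correlated covariates and informative labels. All of these works have order $n$ unknowns, while \eqref{eq:stab} has order $n^2$ unknowns, as many as there are random bits. For the symmetric problem on connected networks, Theumann \cite{The96} obtained formal equations by a diagrammatic expansion and studied an approximation to them.

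\paragraph{Graph expansions.} We build the limit from graph matrices \cite{AMP16}. The fact that sums over connected graphs are asymptotically Gaussian, and that unions of such graphs give Hermite polynomials, is classical \cite{Jan97}. Jones and Pesenti \cite{JP24} developed it into a calculus for iterative algorithms. Potechin and Xu \cite{PX26} combined graph matrices, orthogonal polynomials and free independence to find the sharp asymptotics of the Lov\'asz number of $G(n,1/2)$. De la Cerda, Potechin, Tulsiani and Xu \cite{CPTX26} used that method to construct primal and dual witnesses for ellipsoid fitting. Appendix \ref{app:diagrams} is in the spirit of these works. Our witnesses come from a separation argument rather than from an explicit iteration, and we need no bounds on the operator norms of graph matrices.

\paragraph{From approximate to exact solutions.} Repairing violated constraints with fresh blocks of variables of decreasing size is an idea of Kim and Roche \cite{KR98}. We combine it with Kashin representations \cite{LV10}. The new difficulty is that our fresh variables belong to neurons which have $p$ constraints of their own.

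\section{Main results}\label{sec:main}

\subsection{The asymptotic predictions}

Let $\MP$ be the Marchenko--Pastur law with mean $1$ and variance $1/\alpha$,
\[
\MP({\rm d}x)=(1-\alpha)_+\delta_0+\frac{\alpha\sqrt{(x_+-x)(x-x_-)}}{2\pi x}\mathbf 1_{[x_-,x_+]}(x)\,{\rm d}x,\qquad x_\pm=(1\pm\alpha^{-1/2})^2 .
\]
For $\lambda>0$ and independent $X,X'\sim\MP$, define
\begin{equation}\label{eq:q}
q_0(\lambda):=\frac1\alpha\,\E\frac{X}{X+\lambda},\qquad
q_1(\lambda):=\frac1{2\alpha}\,\E\frac{X+X'}{X+X'+2\lambda}.
\end{equation}
Both numbers lie in $(0,1)$. With $G$ a standard Gaussian, let
\[
b(t):=\E(G+t)_+=t\Phi(t)+\phi(t),\qquad \Omega(t):=\frac{\Phi(t)\,b(-t)}{\Phi(-t)\,b(t)} ,
\]
and put
\begin{equation}\label{eq:odds}
o_k(\lambda):=\frac{q_k(\lambda)}{1-q_k(\lambda)}\quad(k=0,1),\qquad \omega(\lambda):=\Omega\big(\Phi^{-1}(q_1(\lambda))\big).
\end{equation}

\begin{definition}\label{def:kappa}
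The \emph{asymptotic maximum margin} $\kappa^*(\alpha)\ge0$ is given by
\[
\kappa^*(\alpha)^2:=\sup_{\lambda>0}\ \lambda\,\big(o_0(\lambda)-\omega(\lambda)\big)_+ .
\]
\end{definition}

The next lemma, proved in Appendix \ref{app:limits}, connects this definition with \eqref{eq:alphac}.

\begin{lemma}\label{lem:limits}
The functions $o_0,\omega$ are continuous in $(\lambda,\alpha)$, and $\omega(\lambda)/o_0(\lambda)\to\infty$ as $\lambda\to\infty$. The limit $\omega(0+)$ exists in $(0,\infty)$. If $\alpha\le1$, then $o_0(0+)=\infty$. If $\alpha>1$, then $o_0(0+)=1/(\alpha-1)$, and $o_0(0+)-\omega(0+)$ has the same sign as $\alpha_c-\alpha$.
\end{lemma}

\subsection{Main statement}

\begin{theorem}\label{thm:margin}
In the limit \eqref{eq:regime}, $\kappa_n(\Xi)\to\kappa^*(\alpha)$ in probability. Moreover, $\kappa^*(\alpha)>0$ if and only if $\alpha<\alpha_c$.
\end{theorem}

\begin{remark}
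Symmetry enters the formula only through $q_1$. If $q_1$ is replaced by $q_0$, then $o_0>\omega$ exactly when $q_0>1/2$, and the threshold becomes Cover's value $2$.
\end{remark}

\subsection{Proof technique}

The margin has a primal description, in terms of coupling matrices, and a dual one, in terms of nonnegative multipliers for the $np$ constraints. We look for both objects among polynomials in $\Xi$ indexed by series-parallel graphs. In the limit, couplings become vectors $x$ in a Hilbert space $\Ks$, and stabilities and multipliers become random variables in a space $\cH$. The map from couplings to stabilities becomes a bounded operator $T:\Ks\to\cH$. We are led to the dual pair of convex programs
\begin{equation}\label{eq:programs}
\sup\{\kappa:\ \|x\|\le1,\ Tx\ge\kappa\},\qquad\qquad \inf\{\|T^*u\|:\ u\ge0,\ \E u=1\}.
\end{equation}
A feasible point of either program gives a bound on $\kappa_n(\Xi)$. Since the two values coincide, we never have to show that the finite-dimensional optimizer is close to a polynomial.

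To compute the common value, we split an element of $\cH$ into its mean, its Gaussian part and a remainder. Both $T$ and the positivity constraint impose quadratic inequalities on the sizes of these three parts, and the inequalities match.

\section{Proofs}\label{sec:proofs}

Our notation is collected in Appendix \ref{app:notation}. In particular, $\circ$ is the entrywise product, and $\av{\cdot}$ is the root mean square of the entries.

\paragraph{Step 1: The limiting Hilbert spaces.}
We consider finite simple bipartite graphs whose vertices have \emph{neuron} or \emph{pattern} type. Each graph has two roots, and its other vertices are called internal. We define \emph{atoms} and \emph{words} by a simultaneous recursion. Every atom has one root of each type, and the single edge $e$ is an atom.
\begin{itemize}
\item Let $a_1,\dots,a_k$ be atoms, $k\ge1$. Take vertices $v_0,\dots,v_k$ of alternating types, with $v_0$ a neuron, and insert a copy of $a_l$ with roots $v_{l-1},v_l$ for each $l$. The result, rooted at $(v_0,v_k)$, is the word $a_1\cdots a_k$. It is odd or even according to its length $k$. We write $\cS$ for the set of odd words of length at least $3$.
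\item Let $M$ be a finite multiset of elements of $\cS$, with multiplicities $M(S)$. Glue its members along their roots, and join the two roots by an edge if $|M|$ is even. Call the result $[M]$. It is an atom whenever $|M|\neq1$.
\end{itemize}
Thus $[\emptyset]=e$ and $[\{S\}]=S$. By induction, the internal vertices of a word of length at least $2$ induce a connected graph that is adjacent to both roots. The members of $M$ are therefore determined by the components of $[M]$ with its roots removed. Further, $v_1,\dots,v_{k-1}$ are exactly the vertices that separate the roots of a word. Hence different sequences of atoms give non-isomorphic rooted graphs, and $M\mapsto[M]$ is a bijection from multisets onto odd words.

Let $\cH$ and $\cK$ be the real Hilbert spaces having the odd and the even words, respectively, as orthonormal bases. A vector is \emph{finite} if it is a finite combination of words. Let $(G_S)_{S\in\cS}$ be independent standard Gaussians, and let $h_k$ be the orthonormal Hermite polynomials. We identify $\cH$ with the space of square integrable functions of $(G_S)$ through the unitary map
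\begin{equation}\label{eq:ident}
[M]\longmapsto\prod_{S\in\cS}h_{M(S)}(G_S).
\end{equation}
Then $e$ is the constant $1$, the words in $\cS$ span the first Wiener chaos, and the atoms other than $e$ span the chaoses of order at least two. Inequalities between elements of $\cH$ are understood almost surely.

Let $\Ks\subset\cK$ be the subspace fixed by the reversal $a_1\cdots a_k\mapsto a_k\cdots a_1$, and let $\Sym$ be the orthogonal projection onto it. For a word $W$, set $W^-=W'$ if $W=W'e$ for a word $W'$, and $W^-=0$ otherwise. In particular $e^-=0$. With $\beta=\alpha^{-1/2}$, define a bounded operator $T_0:\cK\to\cH$, whose adjoint we also record:
\begin{equation}\label{eq:T}
T_0W=We+\beta W^-\quad(W\text{ even}),\qquad T_0^*W=W^-+\beta\,We\quad(W\text{ odd}).
\end{equation}
Let $T$ be the restriction of $T_0$ to $\Ks$, so that $T^*=\Sym T_0^*$.

We now relate these objects to $\Xi$. For a rooted graph $W$ with $k_1$ internal neuron vertices and $k_2$ internal pattern vertices, let
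\begin{equation}\label{eq:Z}
Z_W(i,l):=\big(n^{k_1}p^{k_2}|\Aut W|\big)^{-1/2}\sum_{\pi}\ \prod_{\{v,v'\}\in E(W)}\Xi_{\pi(v)\pi(v')} .
\end{equation}
Here $\pi$ labels the neuron vertices injectively by $[n]$ and the pattern vertices injectively by $[p]$, and gives the roots the labels $i,l$. In each edge, $v$ is the neuron end. Automorphisms are required to fix the roots. Extending linearly, we get an $n\times p$ matrix $Z_u$ for finite $u\in\cH$, and an $n\times n$ matrix $Z_x$ with zero diagonal for finite $x\in\cK$. Reversal corresponds to transposition, so
\[
J_x:=Z_x/\sqrt n\in\cJ_n\qquad\text{for finite }x\in\Ks .
\]
Finally, let $B_u\in\cJ_n$ be the off-diagonal part of $(Z_u\Xi^\sT+\Xi Z_u^\sT)/(2p)$.

For random variables $X_{n,i}$ indexed by the rows, we write $X_{n,i}\Rightarrow c$ if $\P(\max_{i\le n}|X_{n,i}-c|>\eps)=O(n^{-D})$ for all $\eps,D>0$. The following proposition is proved in Appendix \ref{app:diagrams}.

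\begin{proposition}\label{prop:transfer}
Let $u\in\cH$ and $x\in\Ks$ be finite, and let $\psi:\R\to\R$ be continuous with polynomial growth. Then:
\begin{enumerate}
\item[$(a)$] $p^{-1}\sum_\mu\psi\big((\Xi\circ Z_u)_{i\mu}\big)\Rightarrow\E\psi(u)$, and $p^{-1}\sum_\mu(Z_u)_{i\mu}\Rightarrow0$.
\item[$(b)$] $n^{-1}\sum_j\psi\big((Z_x)_{ij}\big)\Rightarrow\E\psi(\|x\|G)$. In particular, $\|(J_x)_i\|_2\Rightarrow\|x\|$.
\item[$(c)$] $p^{-1}\sum_\mu\psi\big(\Delta_{i\mu}(J_x,0)\big)\Rightarrow\E\psi(Tx)$.
\item[$(d)$] $\|(B_u)_i\|_2\Rightarrow\|T^*u\|$.
\end{enumerate}
\end{proposition}

\paragraph{Step 2: Solution of the limiting program.}
For $u\in\cH$, let $m(u)=\E u$. Let $s(u)$ and $r(u)$ be the norms of the projections of $u$ on the first chaos and on the higher chaoses, so that $\|u\|^2=m(u)^2+s(u)^2+r(u)^2$. The next two lemmas are proved in Appendix \ref{app:limit}. The first is our substitute for Gordon's comparison, and the second describes the positive cone.

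\begin{lemma}\label{lem:comparison}
For all $\lambda>0$, $x\in\Ks$ and $u\in\cH$,
\begin{align}
\lambda\|x\|^2+s(Tx)^2&\ \ge\ \frac{m(Tx)^2}{o_0(\lambda)}+\frac{r(Tx)^2}{o_1(\lambda)},\label{eq:primal}\\
\lambda^{-1}\|T^*u\|^2+s(u)^2&\ \ge\ o_0(\lambda)\,m(u)^2+o_1(\lambda)\,r(u)^2.\label{eq:dual}
\end{align}
\end{lemma}

\begin{lemma}\label{lem:cone}
For all $u\in\cH$ with $u\ge0$, and all $t\in\R$,
\[
s(u)^2\le\Omega(t)\,m(u)^2+\frac{\Phi(t)}{\Phi(-t)}\,r(u)^2 .
\]
\end{lemma}

Together they determine the value of \eqref{eq:programs}.

\begin{proposition}\label{prop:limit}
\begin{enumerate}
\item[$(a)$] We have $\inf\{\|T^*u\|:u\ge0,\ \E u=1\}=\kappa^*(\alpha)$. If $\kappa^*(\alpha)>0$, there is a unit vector $x\in\Ks$ with $Tx\ge\kappa^*(\alpha)$.
\item[$(b)$] $\kappa^*(\alpha)>0$ if and only if $\alpha<\alpha_c$.
\item[$(c)$] If $\alpha>\alpha_c$, then $\inf\{\|T^*u\|:u\ge1\}=0$.
\end{enumerate}
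\end{proposition}

\begin{proof}
Fix $\lambda$ and let $t=\Phi^{-1}(q_1(\lambda))$, so that $\Phi(t)/\Phi(-t)=o_1$ and $\Omega(t)=1/\Omega(-t)=\omega$. Combining \eqref{eq:dual} with Lemma \ref{lem:cone} at $t$ gives
\begin{equation}\label{eq:key1}
\|T^*u\|^2\ge\lambda(o_0-\omega)\,(\E u)^2\qquad\text{for all }u\ge0.
\end{equation}
Next suppose that $Tx\ge\kappa\ge0$, and write $\E[Tx]=\kappa+m$ with $m\ge0$. Combining \eqref{eq:primal} with Lemma \ref{lem:cone} at $-t$, applied to $Tx-\kappa$, gives
\begin{equation}\label{eq:key2}
\lambda\|x\|^2\ge\frac{(\kappa+m)^2}{o_0}-\frac{m^2}{\omega}.
\end{equation}

$(a)$ Let $\kappa$ be the infimum. By \eqref{eq:key1}, $\kappa\ge\kappa^*(\alpha)$, so we may assume $\kappa>0$. Let $x_0$ be the point of least norm in the closure of the convex set $\{T^*u:u\ge0,\ \E u=1\}$. Then $\ip{Tx_0}{u}\ge\|x_0\|^2=\kappa^2$ for every such $u$. Hence $x=x_0/\kappa$ is a unit vector with $Tx\ge\kappa$.

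It remains to show that $\kappa\le\kappa^*(\alpha)$. Put $\rho(\lambda)=\omega/o_0$ and $\rho_0=m/(\kappa+m)$. By \eqref{eq:key2},
\begin{equation}\label{eq:key3}
\rho(\lambda)\ge\rho_0\quad\Longrightarrow\quad\lambda o_0\ge(\kappa+m)^2-m^2/\rho(\lambda)\ge\kappa(\kappa+m).
\end{equation}
If $\rho(\lambda)=\rho_0$ for some $\lambda$, then $\lambda(o_0-\omega)=\lambda o_0(1-\rho_0)\ge\kappa^2$. Otherwise $\rho(\lambda)>\rho_0$ for all $\lambda$, since $\rho$ is continuous and $\rho(\infty)=\infty$. In that case \eqref{eq:key3} gives $\lambda o_0\ge\kappa^2$ for all $\lambda$. As $\omega(0+)$ is finite, $\liminf_{\lambda\to0}\lambda(o_0-\omega)\ge\kappa^2$. In both cases $\kappa^*(\alpha)\ge\kappa$.

$(b)$ If $\alpha<\alpha_c$, then $o_0>\omega$ for small $\lambda$ by Lemma \ref{lem:limits}, so $\kappa^*(\alpha)>0$. Conversely, let $\alpha>1$ and suppose that $Tx\ge\kappa\ge0$ with $\kappa+m>0$. Letting $\lambda\to0$ in \eqref{eq:key2} yields
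\begin{equation}\label{eq:key4}
\frac{\omega(0+)}{o_0(0+)}\le\frac{m^2}{(\kappa+m)^2}.
\end{equation}
If $\kappa^*(\alpha)>0$, we can take $\kappa>0$ by $(a)$. The right side is then less than $1$, and $\alpha<\alpha_c$ by Lemma \ref{lem:limits}.

$(c)$ Suppose that the infimum is positive, and let $x$ be the point of least norm in the closure of $\{T^*u:u\ge1\}$. Then $\ip{Tx}{u}\ge\|x\|^2>0$ for all $u\ge1$. This forces $Tx\ge0$ and $\E[Tx]>0$. Now \eqref{eq:key4} with $\kappa=0$ gives $\alpha\le\alpha_c$.
\end{proof}

\paragraph{Step 3: Upper bounds from dual vectors.}
Fix $\eps>0$ and a finite $u\in\cH$, and set $\Lambda=\Xi\circ Z_u$. For $(J,\theta)\in\cJ_n\times\R^n$, write $\Delta=\Delta(J,\theta)$ and $d_i=(\|J_i\|_2^2+\theta_i^2)^{1/2}$. By Proposition \ref{prop:transfer}$(a),(d)$, with high probability and simultaneously for all $(J,\theta)$,
\begin{equation}\label{eq:weak}
\frac1p\ip{\Lambda}{\Delta}=\ip{B_u}{J}-\sum_i\frac{\theta_i}{p}\sum_\mu(Z_u)_{i\mu}\le\big(\|T^*u\|+\eps\big)\sum_id_i .
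\end{equation}
Also $\|\Xi\|_{\rm op}\le C\sqrt p$ with high probability, and so $\av{\Delta_i}\le Cd_i$.

\emph{Upper bound in Theorem \ref{thm:margin}.} By Proposition \ref{prop:limit}$(a)$ and density, we can choose a finite $u$ with
\[
\E u\ge1-\eps,\qquad\|u_-\|\le\eps,\qquad\|T^*u\|\le\kappa^*(\alpha)+\eps .
\]
Suppose that $J\ne0$, $\theta=0$, and $\Delta_{i\mu}\ge\kappa d_i$ for all $i,\mu$, with $\kappa\ge0$. By Proposition \ref{prop:transfer}$(a)$, with high probability every row satisfies
\[
\frac1p\ip{\Lambda_i}{\Delta_i}\ge\frac{\kappa d_i}{p}\sum_\mu(\Lambda_{i\mu})_+-\av{(\Lambda_i)_-}\av{\Delta_i}\ge\big(\kappa(1-2\eps)-C\eps\big)d_i .
\]
Summing over $i$ and using \eqref{eq:weak}, we get $\kappa(1-2\eps)\le\kappa^*(\alpha)+C\eps$. Since $\eps$ is arbitrary, this is the required bound.

\emph{Proof of Theorem \ref{thm:capacity}$(b)$.} We use the following theorem of \cite{LPRTV05}. If $p/n\to\alpha>1$ and $A$ is a $p\times n$ matrix of independent uniform signs, then with high probability $\|Ay\|_1\ge cp\|y\|_2$ for all $y\in\R^n$, where $c=c(\alpha)>0$. The $p\times(n+1)$ matrix $(\Xi^\sT,-\mathbf 1)$ becomes a matrix of independent signs when its rows are multiplied by independent signs, and this operation preserves $\ell_1$ norms. Hence, with high probability, $\|\Delta_i\|_1\ge cp\,d_i$ for all $i$ and all $(J,\theta)$.

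By Proposition \ref{prop:limit}$(c)$, there is a finite $u$ with $\|(1-u)_+\|\le\eps$ and $\|T^*u\|\le\eps$. With high probability, whenever $\Delta\ge0$,
\[
\frac1p\ip{\Lambda_i}{\Delta_i}\ge\frac1p\|\Delta_i\|_1-\av{(1-\Lambda_i)_+}\av{\Delta_i}\ge(c-C\eps)d_i .
\]
For small $\eps$ this contradicts \eqref{eq:weak}, unless every $d_i$ vanishes. \qed

\paragraph{Step 4: Lower bounds from primal vectors.}
Propositions \ref{prop:transfer} and \ref{prop:limit} give couplings for which the violations of the margin constraints are small in mean square in each row. A small positive fraction of the constraints may still fail. Appendix \ref{app:round} shows that all of them can be repaired with the help of a few additional neurons.

\begin{proposition}\label{prop:round}
Let $p/n\to\alpha<\alpha_c$, and fix $\gamma\in(0,1)$ and $\eta>0$. Let $\gamma n\le N\le n$, and let $\Xi^+$ be an $(n+N)\times p$ matrix of independent uniform signs. Then $\kappa_{n+N}(\Xi^+)\ge\kappa^*(\alpha)-\eta$ with high probability.
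\end{proposition}

Let $\alpha<\alpha_c$, and take $\gamma<1/2$ with $(1+\gamma)\alpha<\alpha_c$. We apply the proposition with $\Xi^+=\Xi$, treating $\lfloor n/(1+\gamma)\rfloor$ neurons as the original ones and the others as additional. This gives $\kappa_n(\Xi)\ge\kappa^*((1+\gamma)\alpha)-\eta$ with high probability. The function $\kappa^*$ is a supremum of continuous functions of $\alpha$, so it is lower semicontinuous. Letting $\gamma,\eta\to0$ proves the lower bound in Theorem \ref{thm:margin}. For $\alpha\ge\alpha_c$ the lower bound is trivial.

Together with Step 3 and Proposition \ref{prop:limit}$(b)$, this proves Theorem \ref{thm:margin}. Theorem \ref{thm:capacity}$(a)$ follows because a positive margin makes all stabilities positive. \qed

\appendix

\section{Notation}\label{app:notation}

We write $A_i$ for the $i$-th row of a matrix $A$, and $\|A\|_\infty$ for its largest entry in absolute value. For $y\in\R^p$ and $A\in\R^{n\times p}$ we set
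\[
\av{y}=p^{-1/2}\|y\|_2,\qquad\av{A}=(np)^{-1/2}\|A\|_F .
\]
Inequalities, absolute values, positive and negative parts $t_\pm=\max(\pm t,0)$, and addition of scalars act entrywise. To \emph{clip} a number at level $L$ is to project it on $[-L,L]$.

The constants $c,C$ depend only on $\alpha$ and may change from line to line. Constants denoted by $K$ may depend on further parameters, but never on $n$. ``With high probability'' means with probability tending to one.

We use the standard norm bounds for matrices with independent sub-Gaussian entries, Hoeffding's inequality and net arguments, as presented in \cite[Chapters 2 and 4]{Ver18}. We also use Bonami's inequality \cite[Chapter 9]{OD14}: a polynomial $X$ of degree $d$ in independent signs satisfies $\|X\|_{L^q}\le(q-1)^{d/2}\|X\|_{L^2}$ for $q\ge2$.

\section{Reduction to the limiting program: Proof of Proposition \ref{prop:transfer}}\label{app:diagrams}

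In this appendix, implicit constants may depend on the graphs involved. We write $X\simeq X'$ if $X-X'$ is a polynomial in $\Xi$ of bounded degree whose $L^2$ norm is $O(n^{-1/2})$, uniformly in the indices. By Bonami's inequality, $X\simeq0$ implies $\P(|X|>n^{-1/4})=O(n^{-D})$ for every $D$. It also implies $XY\simeq0$ whenever $Y$ has bounded degree and bounded $L^2$ norm.

All our estimates come from one observation. Take a fixed simple bipartite graph, pin some of its vertices to distinct labels, and sum the product of the edge variables over the injective labelings of the remaining $v$ vertices. If $z$ of these free vertices are isolated, then
\begin{equation}\label{eq:count}
\text{the sum has $L^2$ norm }O(n^{(v+z)/2}).
\end{equation}
Indeed, the isolated vertices contribute a factor $O(n^z)$. What remains is a sum of $O(n^{v-z})$ monomials, each repeated at most $v!$ times, and distinct monomials are orthonormal.

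Let $M$ be a multiset of words of length at least $2$, all of the same parity. We denote by $Z^M$ the matrix \eqref{eq:Z} of the graph obtained by gluing the members of $M$ along their roots, with no edge added. In the even case we consider off-diagonal entries only.

\begin{lemma}\label{lem:hermite}
We have $Z^M(i,l)\simeq\prod_Sh_{M(S)}\big(Z_S(i,l)\big)$.
\end{lemma}

\begin{proof}
Let $Y^M$ and $Y_S$ be the $(i,l)$ entries of $Z^M$ and $Z_S$ with the automorphism factors omitted. Expand $Y^MY_S$ according to the partial matching of the internal vertices that receive equal labels. Edges that are doubled cancel, since $\Xi_{j\mu}^2=1$. If $k$ pairs are matched and $z$ internal vertices become isolated, then the term has $L^2$ norm $O(n^{(z-k)/2})$ by \eqref{eq:count}. Only matched vertices can become isolated, so the term is $\simeq0$ unless $z=k$.

The term $k=0$ equals $Y^{M+S}$. If $z=k\ge1$, every edge at a matched vertex cancels, so its internal neighbors in both factors are matched too. Since the interiors of the words are connected, the matching is a root-preserving isomorphism from $S$ onto a member of $M$. There are $M(S)|\Aut S|$ such matchings, and each contributes $(1+O(1/n))Y^{M-S}$.

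The glued graph has $\prod_SM(S)!\,|\Aut S|^{M(S)}$ automorphisms. Restoring the normalization, we get entrywise
\[
Z^MZ_S\simeq\sqrt{M(S)+1}\,Z^{M+S}+\sqrt{M(S)}\,Z^{M-S}.
\]
This is the recurrence of the Hermite polynomials. The claim follows by induction from $Z^\emptyset=1$.
\end{proof}

\begin{lemma}\label{lem:mult}
Let $\beta_n=\sqrt{n/p}$. Then
\begin{align*}
n^{-1/2}(Z_W\Xi)_{i\mu}&\simeq Z_{We}(i,\mu)+\beta_nZ_{W^-}(i,\mu)&&\text{for even }W,\\
\sqrt n\,p^{-1}(Z_W\Xi^\sT)_{ij}&\simeq Z_{W^-}(i,j)+\beta_nZ_{We}(i,j)&&\text{for odd $W$ and }i\ne j.
\end{align*}
\end{lemma}

\begin{proof}
Let $W$ be even, with $v$ internal vertices, and expand $n^{-1/2}\sum_jZ_W(i,j)\Xi_{j\mu}$. The labelings of $W$ that do not use $\mu$ give exactly $Z_{We}(i,\mu)$, because $|\Aut(We)|=|\Aut W|$.

Consider the labelings that assign $\mu$ to a given internal vertex $y$. Now $y$ is pinned, the last root is free, and the edge between them is toggled. There are $v$ free vertices and the normalization is of order $n^{-(v+1)/2}$. By \eqref{eq:count}, this term is $\simeq0$ unless the last root becomes isolated. The roots of an atom other than $e$ have degree at least two. The exception therefore occurs only when $W=W'e$ and $y$ is the last root of $W'$. The sum over $j$ then gives a factor $n-O(1)$, and the normalizations of $W$ and $W'$ differ by $p^{-1/2}$. This term equals $(1+O(1/n))\beta_nZ_{W'}(i,\mu)$.

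For odd $W$, the same argument with the two types exchanged gives
\[
p^{-1/2}(Z_W\Xi^\sT)_{ij}\simeq Z_{We}(i,j)+\beta_n^{-1}Z_{W^-}(i,j).
\]
The assumption $j\neq i$ excludes a collision with the first root. Multiplying by $\beta_n$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
If the second root of a graph is not isolated, then the row averages of its matrix \eqref{eq:Z} are $\simeq0$. This is \eqref{eq:count} with the second root made free. In particular, the second claim of $(a)$ holds.

For a multiset $M$ in $\cS$, we have $Z_{[M]}(i,\mu)=\Xi_{i\mu}^{|M|+1}Z^M(i,\mu)$. Since $h_k$ has the parity of $k$, Lemma \ref{lem:hermite} gives
\begin{equation}\label{eq:entry}
\Xi_{i\mu}Z_{[M]}(i,\mu)\simeq\prod_Sh_{M(S)}\big(\Xi_{i\mu}Z_S(i,\mu)\big).
\end{equation}
For $M\ne\emptyset$, the row averages of the left side are $\simeq0$. Hence, for each finite set $F\subset\cS$, every moment of the empirical law of $(\Xi_{i\mu}Z_S(i,\mu))_{S\in F}$, $\mu\le p$, converges in the sense $\Rightarrow$ to the corresponding moment of $(G_S)_{S\in F}$. In the same way, Lemma \ref{lem:hermite} shows that along each row the entries of finitely many even words have, in the limit, the moments of independent standard Gaussians.

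By \eqref{eq:ident} and \eqref{eq:entry}, $(\Xi\circ Z_u)_{i\mu}$ is the polynomial $u$ evaluated at $(\Xi_{i\mu}Z_S(i,\mu))_S$, up to an error $\simeq0$. By Lemma \ref{lem:mult}, we have entrywise
\[
\Delta(J_x,0)\simeq\Xi\circ Z_{T_nx},\qquad\sqrt n\,B_u\simeq Z_{T_n^*u},
\]
where $T_n$ is $T$ with $\beta$ replaced by $\beta_n$.

Each remaining assertion thus concerns the row average of a continuous function, with polynomial growth, of finitely many asymptotically Gaussian entries, an error term, and $\beta_n$. The joint moments of these variables converge to those of a degenerate Gaussian law. By the method of moments, given such a function and $\eps>0$, there are $k$ and $\eps'>0$ with the following property: any law whose moments up to order $k$ are within $\eps'$ of the limiting ones integrates the function to within $\eps$ of its limiting value. This proves $(a)$--$(d)$.
\end{proof}

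\section{Properties of the limiting program}\label{app:limit}

\subsection{Proof of Lemma \ref{lem:comparison}}

Let $Q=T(\lambda+T^*T)^{-1}T^*$. We first show that, for atoms $a$ and $a'$,
\begin{equation}\label{eq:Q}
\ip{a}{Qa'}=\begin{cases}q_0(\lambda)&\text{if }a=a'=e,\\ q_1(\lambda)&\text{if }a=a'\ne e,\\0&\text{if }a\neq a'.\end{cases}
\end{equation}

Let $\widehat L$ be the tridiagonal operator on $\ell^2(\{0,1,\dots\})$ with diagonal entries $1+\beta^2$ and off-diagonal entries $\beta$. Let $L$ be the same operator with its first diagonal entry replaced by $1$. The spectral measure of $\widehat L$ at the first basis vector is the semicircle law on $[x_-,x_+]$, which is $x\,\MP({\rm d}x)$. The spectral measure of $L$ is $\MP$. Indeed, if $g(z)$ is the Stieltjes transform of $\MP$, then that of $x\,\MP({\rm d}x)$ is $1+zg(z)$. By Schur's formula, the first diagonal entry of $(L-z)^{-1}$ is $(1-z-\beta^2(1+zg(z)))^{-1}$, which equals $g(z)$ by the Marchenko--Pastur equation.

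By \eqref{eq:T}, for an even word $W$,
\begin{equation}\label{eq:TT}
T_0^*T_0W=W+\beta\,Wee+\beta^2\,W^-e+\beta\,(W^-)^- .
\end{equation}
Let $\cK_e$ be the closed span of the words $e^{2k}$, $k\ge1$. For an atom $a\ne e$, let $\cK_a$ be the closed span of the words $e^kae^l$ with $k+l$ odd. These subspaces are mutually orthogonal. They are invariant under reversal and under $T_0^*T_0$, and $T^*a\in\cK_a$ for every atom $a$. This proves the last case of \eqref{eq:Q}.

On $\cK_e$, the operator $T^*T$ acts as $\widehat L$, and $T^*e=\beta\,ee$ is $\beta$ times the first basis vector. Hence $\ip{e}{Qe}=\beta^2\,\E[X/(\lambda+X)]=q_0(\lambda)$.

For $a\ne e$, the space $\cK_a\cap\Ks$ has the orthonormal basis
\[
y_{jk}=\big(e^{2j}ae^{2k+1}+e^{2k+1}ae^{2j}\big)/\sqrt2,\qquad j,k\ge0 .
\]
By \eqref{eq:TT}, $T_0^*T_0$ changes only the number of trailing $e$'s. It acts as $L$ when that number is even, and as $\widehat L$ when it is odd. After symmetrizing, we find in the basis $(y_{jk})$ that
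\[
T^*T=\tfrac12\big(L\otimes I+I\otimes\widehat L\big),\qquad T^*a=\beta\Sym(ae)=\frac{\beta}{\sqrt2}\,y_{00}.
\]
Therefore
\[
\ip{a}{Qa}=\frac{\beta^2}{2}\,\E\frac{X'}{\lambda+(X+X')/2}=q_1(\lambda),
\]
where the last step uses the symmetry between $X$ and $X'$. This proves \eqref{eq:Q}.

Now let $h=Tx$, let $h_{\ge2}$ be its projection on the higher chaoses, and set $y=m(h)/q_0+h_{\ge2}/q_1$. By \eqref{eq:Q}, both $\ip{h}{y}$ and $\ip{y}{Qy}$ equal $m(h)^2/q_0+r(h)^2/q_1$. By Cauchy--Schwarz,
\[
\ip{h}{y}^2=\ip{x}{T^*y}^2\le\ip{x}{(\lambda+T^*T)x}\,\ip{y}{Qy}.
\]
Thus $\lambda\|x\|^2+\|h\|^2\ge m(h)^2/q_0+r(h)^2/q_1$. Subtracting $m(h)^2+r(h)^2$ gives \eqref{eq:primal}.

Since $(I-Q)^{-1}=I+TT^*/\lambda$, we also have, for every $y$,
\[
\ip{u}{y}^2\le\big(\|u\|^2+\lambda^{-1}\|T^*u\|^2\big)\ip{y}{(I-Q)y}.
\]
The choice $y=m(u)/(1-q_0)+u_{\ge2}/(1-q_1)$ gives \eqref{eq:dual} in the same way. \qed

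\subsection{Proof of Lemma \ref{lem:cone}}

We may assume that $s:=s(u)>0$ and $m(u)=1$. Since $b(t)-t=b(-t)$, the claim is equivalent to
\begin{equation}\label{eq:cone2}
\Phi(t)\|u\|^2-s^2\ge t\,\Phi(t)/b(t).
\end{equation}
The projection of $u$ on the first chaos is $sG$ for a standard Gaussian $G$. For $\tau\in\R$, let $u_\tau=(G+\tau)_+/b(\tau)$. Then
\[
\E u_\tau=1,\qquad s_\tau:=\E[u_\tau G]=\frac{\Phi(\tau)}{b(\tau)},\qquad\|u_\tau\|^2=\frac{s_\tau+\tau}{b(\tau)} .
\]
The function $b$ is log-concave, being an iterated integral of $\phi$. Hence $s_\tau=(\log b)'(\tau)$ is nonincreasing. It tends to $\infty$ as $\tau\to-\infty$ and to $0$ as $\tau\to\infty$, so we can choose $\tau$ with $s_\tau=s$. Using $u\ge0$,
\[
\|u\|^2\ge2\E[uu_\tau]-\|u_\tau\|^2\ge\frac{2\E[u(G+\tau)]}{b(\tau)}-\|u_\tau\|^2=\|u_\tau\|^2 .
\]
The left side of \eqref{eq:cone2} is thus at least $F(\tau):=\Phi(t)\|u_\tau\|^2-s_\tau^2$.

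The identities $s_\tau'=\phi(\tau)/b(\tau)-s_\tau^2$ and $1-\tau s_\tau=\phi(\tau)/b(\tau)$ show that $\|u_\tau\|^2$ has derivative $2s_\tau'/b(\tau)$. Consequently
\[
F'(\tau)=\frac{2s'_\tau}{b(\tau)}\big(\Phi(t)-\Phi(\tau)\big).
\]
So $F$ is minimized at $\tau=t$, where it equals $t\Phi(t)/b(t)$. \qed

\subsection{Proof of Lemma \ref{lem:limits}}\label{app:limits}

Continuity follows from the weak continuity of $\alpha\mapsto\MP$. Write $t=\Phi^{-1}(q_1(\lambda))$. As $\lambda\to\infty$, we have $q_0\sim1/(\alpha\lambda)$ and $q_1\sim1/(2\alpha\lambda)$. Hence $t\to-\infty$, and $\omega/o_0=(o_1/o_0)\,b(-t)/b(t)\to\infty$.

As $\lambda\to0$, $q_0\to\min(1,1/\alpha)$. Also $q_1\to1-\alpha/2$ if $\alpha\le1$, and $q_1\to1/(2\alpha)$ if $\alpha\ge1$. This gives the stated limits.

Finally let $\alpha>1$, and evaluate everything at $\lambda=0+$. Then $t=-a$, where $a>0$ solves $\Phi(-a)=1/(2\alpha)$. Since $\Phi(-t)b(t)+\Phi(t)b(-t)=\phi(t)$, we have
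\[
\frac1{1+\omega}=\frac{\Phi(a)\,b(-a)}{\phi(a)},\qquad\frac1{1+o_0}=1-\frac1\alpha=\Phi(a)-\Phi(-a).
\]
The first quantity minus the second equals $\Phi(-a)\big(\phi(a)-a\Phi(a)\big)/\phi(a)$. So $o_0-\omega$ has the sign of $a_*-a$, which is the sign of $\alpha_c-\alpha$. \qed

\section{From approximate to exact storage: Proof of Proposition \ref{prop:round}}\label{app:round}

Write $\kappa=\kappa^*(\alpha)>0$. We call the first $n$ neurons the \emph{core}, and denote their $n\times p$ pattern matrix by $\Xi$. Each additional neuron has an independent uniform row $\zeta\in\{\pm1\}^p$. We connect it to the core only, with couplings $w\in\R^n$. Its own stabilities are then $\zeta\circ\Xi^\sT w$, and by symmetry it adds $w\zeta^\sT$ to the matrix of fields acting on the core.

A \emph{rule} is a map $f:\{\pm1\}^p\to\R^n$, which may depend on $\Xi$. In this appendix, $\E$ and $\P_\zeta$ refer to $\zeta$ alone. The \emph{drift} of a rule is the $n\times p$ matrix $\cD f:=n\,\E[f(\zeta)\zeta^\sT]$. By Bessel's inequality,
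\begin{equation}\label{eq:bessel}
\av{(\cD f)_j}\le C\sqrt n\,(\E f_j^2)^{1/2},\qquad\av{\cD f}\le C\,(\E\|f\|_2^2)^{1/2}.
\end{equation}
We will construct a rule that satisfies all the constraints of the new neuron, and whose drift cancels most of a prescribed matrix of violations in the core.

\subsection{Regularity of the core}

\begin{lemma}\label{lem:regular}
For each $\delta>0$ there are $\nu,K>0$ such that the following hold with high probability.
\begin{enumerate}
\item[$(a)$] $\|\Xi\|_{\rm op}\le C\sqrt n$.
\item[$(b)$] For every $v\in\R^p$ with at most $\nu p$ nonzero entries, we can write $\Xi v/n=x+x'$ and $\Xi^\sT\Xi v/n=v+y+y'$, where
\[
\max\big(\sqrt n\|x\|_\infty,\|y\|_\infty\big)\le K\av{v},\qquad\max\big(\|x'\|_2,\av{y'}\big)\le\delta\av{v}.
\]
\item[$(c)$] For every $y\in\R^p$ there is $\cP(y)\in\R^n$ with
\[
\sqrt n\,\|\cP(y)\|_\infty\le C\av{y},\qquad\|\Xi^\sT\cP(y)-y\|_\infty\le C\av{y}.
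\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part $(a)$ is standard. For $(b)$, fix a small $\delta'>0$. If $\nu$ is small enough, then with high probability
\begin{equation}\label{eq:rip}
\|\Xi_{I,S}\|_{\rm op}\le\delta'\sqrt n,\qquad\big\|\Xi_{[n],S}^\sT\Xi_{[n],S}/n-{\rm Id}\big\|_{\rm op}\le\delta'
\end{equation}
for all sets $I$ of at most $2\nu n$ rows and $S$ of at most $3\nu p$ columns. Indeed, each pair fails with probability at most $4e^{-c\delta'^2n}$, and there are $e^{O(\nu\log(1/\nu))n}$ pairs.

Let $x'$ be the restriction of $\Xi v/n$ to its $\lceil\nu n\rceil$ largest entries in absolute value. Let $y'$ be the restriction of $\Xi^\sT\Xi v/n-v$ to its $\lceil\nu p\rceil$ largest entries. By \eqref{eq:rip}, both $\|x'\|_2$ and $\av{y'}$ are at most $C\delta'\av v$. The remaining entries are bounded by $\|x'\|_2/\sqrt{\nu n}$ and $\av{y'}/\sqrt\nu$, respectively. This proves $(b)$.

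Part $(c)$ bounds the norm $y\mapsto\min_w\max(\sqrt n\|w\|_\infty,\|y-\Xi^\sT w\|_\infty)$. By duality, it is equivalent to
\[
\mathcal N(u):=\frac{\|u\|_1}{p}+\frac{\|\Xi u\|_1}{p\sqrt n}\ge c\qquad\text{whenever }\av u=1 .
\]
We use the construction above with a fixed small $\delta'$ that depends only on $\alpha$. Let $v$ keep the $\lfloor\nu p\rfloor$ largest entries of $u$. Then $\|u-v\|_\infty\le C\mathcal N(u)$. By \eqref{eq:rip}, $\|\Xi v/n\|_2\ge c\av v$, and hence $\|x\|_2\ge c\av v$. As $x$ is a restriction of $\Xi v/n$,
\[
\|\Xi v/n\|_1\ge\|x\|_2^2/\|x\|_\infty\ge c\sqrt n\,\av v .
\]
On the other hand, $\|\Xi(u-v)/n\|_1\le C\sqrt n\,\av{u-v}$ by $(a)$. Therefore $\mathcal N(u)\ge c-C\mathcal N(u)$, which gives the claim.
\end{proof}

\subsection{A rule that stores the patterns at the new neuron}

\begin{lemma}\label{lem:base}
For each $\eps\in(0,1)$ there is $K$ such that, with high probability, there are a rule $f^0$ and a set $\Gamma$ with $\P_\zeta(\zeta\notin\Gamma)\le n^{-2}$ that satisfy:
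\begin{enumerate}
\item[$(a)$] $\zeta\circ\Xi^\sT f^0\ge\kappa-C\eps$ and $\|f^0\|_2\le1+C\eps$ for $\zeta\in\Gamma$.
\item[$(b)$] $\|f^0\|_\infty\le K/\sqrt n$ for all $\zeta$.
\item[$(c)$] $\av{(|\cD f^0|-K)_+}\le C\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{prop:limit}$(a)$, there is a finite $x=\sum_Wx_WW\in\Ks$ with $\|x\|\le1$ and $\|(\kappa-Tx)_+\|\le\eps/2$. Append $\zeta$ to $\Xi$ as row $n+1$, and form $J_x$ for the enlarged matrix. Let $g(\zeta)\in\R^n$ be its last row without the diagonal entry. Let $\tilde g$ be $g$ clipped at level $K_1/\sqrt n$, and let $\Gamma$ be the set of $\zeta$ for which
\[
\|g\|_2\le1+\eps,\qquad\|g-\tilde g\|_2\le\eps,\qquad\av{(\kappa-\zeta\circ\Xi^\sT g)_+}\le\eps .
\]
If $K_1$ is large, Proposition \ref{prop:transfer}$(b),(c)$ shows that these conditions fail with probability $O(n^{-D})$ over $(\Xi,\zeta)$, for every $D$. Moreover $\|g\|_2\le n^{O(1)}$ deterministically. By Markov's inequality, with high probability over $\Xi$,
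\[
\P_\zeta(\zeta\notin\Gamma)\le n^{-2},\qquad\E\big[\|g\|_2^2\mathbf 1_{\Gamma^c}\big]\le\eps^2 .
\]
Set $f^0=0$ outside $\Gamma$. On $\Gamma$, set
\[
f^0=\tilde g+\cP(y),\qquad y=\zeta\circ(\kappa-\zeta\circ\Xi^\sT\tilde g)_+ .
\]
Here $\av y\le C\eps$, so Lemma \ref{lem:regular}$(c)$ gives $(a)$ and $(b)$. It also gives $\E\|f^0-g\|_2^2\le C\eps^2$. By \eqref{eq:bessel}, it suffices to prove $(c)$ with $g$ in place of $f^0$.

Every monomial of $Z_W(j,n+1)$ is multilinear in $\zeta$, of degree equal to the degree of the last root of $W$. Only the words that end in $e$ can therefore contribute to the drift, and
\[
\cD g=\sum_Wx_W\,(\beta+o(1))\,Z_{W^-},
\]
where the matrices on the right are computed from $\Xi$. By Proposition \ref{prop:transfer}$(a)$, the average fourth power of the entries of $\cD g$ is bounded with high probability. This gives $(c)$ for large $K$.
\end{proof}

\subsection{A rule that repairs the core}

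A linear rule can produce any prescribed drift, but it may create a few large negative stabilities at the new neuron. We cancel these by a Hebbian term. The point of the next proof is that the drift of this term has the favorable sign in every entry, so it does not undo the repair.

\begin{lemma}\label{lem:repair}
For each $\delta\in(0,1)$ there is $K$ such that the following holds with high probability. For every $n\times p$ matrix $V\ge0$ with $\av V\le1$, there is a rule $f$ such that:
\begin{enumerate}
\item[$(a)$] For all $\zeta$ and $j$, we have $\zeta\circ\Xi^\sT f\ge-K$, $\|f\|_2\le K$ and $|f_j|\le K(1+\av{V_j})/\sqrt n$.
\item[$(b)$] The matrix $R=(V-\Xi\circ\cD f)_+$ satisfies $\av R\le C\delta$, and $\av{R_j}\le C\delta\av{V_j}+K$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work on the event of Lemma \ref{lem:regular} for the given $\delta$.

\emph{The linear term.} Let $U=\Xi\circ V$ and $f^1=U\zeta/n$, so that $\Xi\circ\cD f^1=V$. The field at the new neuron is $\Xi^\sT f^1=A\zeta$ with $A=\Xi^\sT U/n$. Note that $A_{\mu\mu}=n^{-1}\sum_jV_{j\mu}\ge0$. Put $z=(A-\diag A)\zeta$. Then
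\[
\E\|f^1\|_2^2\le C,\qquad\E\av z^2\le\|A\|_F^2/p\le C,\qquad\E(f_j^1)^2\le C\av{V_j}^2/n .
\]
Since $f^1$ and $z$ are linear in $\zeta$, each corresponding fourth moment is at most three times the square of the second moment. Consider the event $\cB=\{\|f^1\|_2\le1/\delta,\ \av z\le1/\delta\}$. We have $\P_\zeta(\cB^c)\le C\delta^4$, and by Cauchy--Schwarz
\begin{equation}\label{eq:badB}
\E\big[(\|f^1\|_2^2+\av z^2)\mathbf 1_{\cB^c}\big]\le C\delta^2,\qquad\E\big[(f^1_j)^2\mathbf 1_{\cB^c}\big]\le C\delta^2\av{V_j}^2/n .
\end{equation}
Let $\tilde f^1_j$ be $f_j^1$ clipped at level $\av{V_j}/(\delta\sqrt n)$. The fourth moment bound gives
\begin{equation}\label{eq:clip}
\E(f^1_j-\tilde f^1_j)^2\le C\delta^2\av{V_j}^2/n,\qquad\E\|f^1-\tilde f^1\|_2^2\le C\delta^2 .
\end{equation}

\emph{The Hebbian term.} Let $K_1=1/(\delta\sqrt\nu)$, and define
\[
v_\mu=\zeta_\mu(|z_\mu|-K_1)_+,\qquad f^2=\Xi v/n .
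\]
Then $\av v\le\av z$ and $\|f^2\|_2\le C\av z$. Also
\begin{equation}\label{eq:own}
\zeta_\mu(A\zeta+v)_\mu=A_{\mu\mu}+\zeta_\mu z_\mu+(|z_\mu|-K_1)_+\ge-K_1 .
\end{equation}
The variable $z_\mu$ does not involve $\zeta_\mu$. Hence $\E[v_\mu\zeta_{\mu'}]=0$ for $\mu'\ne\mu$, and
\begin{equation}\label{eq:sign}
(\Xi\circ\cD f^2)_{j\mu}=\E(|z_\mu|-K_1)_+\ge0 .
\end{equation}

\emph{The rule.} Set $f=0$ outside $\cB$. On $\cB$, the vector $v$ has at most $\nu p$ nonzero entries. Lemma \ref{lem:regular}$(b)$ then gives $f^2=x+x'$ and $\Xi^\sT f^2=v+y+y'$. We set
\[
f=\tilde f^1+x+\cP(y''),\qquad y''=\Xi^\sT(f^1-\tilde f^1+x')-y' .
\]
We have $\av{y''}\le C(\|f^1-\tilde f^1\|_2+\delta\av z)$. So $\av{y''}\le C/\delta$ on $\cB$, and $\E[\av{y''}^2\mathbf 1_\cB]\le C\delta^2$ by \eqref{eq:clip}. By construction,
\[
\Xi^\sT f=A\zeta+v+y+\big(\Xi^\sT\cP(y'')-y''\big).
\]
On $\cB$, the last two terms have entries bounded by a constant, and so does $\sqrt n\,(x+\cP(y''))$. Together with \eqref{eq:own}, this proves $(a)$.

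For $(b)$, the bounds above, together with \eqref{eq:badB} and \eqref{eq:clip}, yield
\[
\E\|f-f^1-f^2\|_2^2\le C\delta^2,\qquad\E(f_j-f_j^1)^2\le\big(C\delta^2\av{V_j}^2+K'\big)/n
\]
for a constant $K'$. By \eqref{eq:sign}, $R\le|\cD(f-f^1-f^2)|$. We also have $R\le|\cD(f-f^1)|$. Both claims now follow from \eqref{eq:bessel}.
\end{proof}

\begin{corollary}\label{cor:rule}
For each $0<\delta<\min(1,\kappa)$ there is $K\ge1$ such that, with high probability, there is a set $\Gamma$ depending only on $\Xi$, with $\P_\zeta(\zeta\notin\Gamma)\le n^{-2}$ and the following property. For every $V\ge0$ with $\av V\le1$, there is a rule $w$ such that:
\begin{enumerate}
\item[$(a)$] For $\zeta\in\Gamma$, $w\ne0$ and $\zeta\circ\Xi^\sT w\ge(\kappa-\delta)\|w\|_2$.
\item[$(b)$] For all $\zeta$ and $j$, $|w_j|\le K(1+\av{V_j})/\sqrt n$.
\item[$(c)$] $\Xi\circ\cD w\ge V-K-R$, where $R\ge0$, $\av R\le\delta$, and $\av{R_j}\le\delta\av{V_j}+K$ for all $j$.
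\end{enumerate}
\end{corollary}

\begin{proof}
Take $f$ from Lemma \ref{lem:repair} with parameter $c\delta$, where $c$ is small, and let $K'$ be its constant. Take $f^0$ from Lemma \ref{lem:base} with parameter $\eps$, and let $K''$ be its constant. Put $w=f+Lf^0$. On $\Gamma$,
\[
\zeta\circ\Xi^\sT w\ge L(\kappa-C\eps)-K',\qquad\|w\|_2\le L(1+C\eps)+K' .
\]
Choose first $L$ large, and then $\eps=c\delta/L$. This gives $(a)$, and $(b)$ is immediate.

For $(c)$, take $R=(V-\Xi\circ\cD f)_++L(|\cD f^0|-K'')_+$. The second term has root mean square at most $CL\eps\le\delta/2$. By \eqref{eq:bessel} and Lemma \ref{lem:base}$(b)$, each of its rows has root mean square at most $CLK''$.
\end{proof}

\subsection{Iterating the repair}

Fix $\delta\le\min(1/48,\eta,\kappa/2)$. Let $K$ and $\Gamma$ be given by Corollary \ref{cor:rule}, and put $K_2=K/\delta$. Let $\eps_0>0$ be a small constant, to be chosen last, and set $\eps_t=16^{-t}\eps_0$. The constants $K_3,K_4,\dots$ below do not depend on $\eps_0$ or $t$.

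\paragraph{Initialization.} By Propositions \ref{prop:transfer} and \ref{prop:limit}, with high probability there is $J\in\cJ_n$, depending only on $\Xi$, such that for all $j$
\[
\|J_j\|_2\le1+\eps_0,\qquad\av{(\kappa-\Delta_j(J,0))_+}\le\eps_0 .
\]
These are the couplings within the core. We attach further neurons in stages $t=0,\dots,t_*-1$, where $t_*=\lceil\frac18\log_2n\rceil$. Let $H^t$ be the matrix of fields on the core before stage $t$, so that $H^0=J\Xi$. We maintain a number $\kappa^t$ and a matrix $V^t\ge0$ such that
\begin{equation}\label{eq:inv}
\Xi\circ H^t\ge\kappa^t-V^t,\qquad\av{V^t}\le\eps_t,\qquad\max_j\av{V_j^t}\le K_2\eps_t .
\end{equation}
At $t=0$, this holds with $\kappa^0=\kappa$ and $V^0=(\kappa-\Delta(J,0))_+$.

\paragraph{One stage.} Take $n_t=\lfloor2^{-t-1}\gamma n\rfloor$ unused neurons, with rows $\zeta^1,\dots,\zeta^{n_t}$. There are enough of them, since $\sum_tn_t\le N$. Let $w$ be the rule of Corollary \ref{cor:rule} for $V^t/\eps_t$. It is independent of these rows, and it satisfies $\|w\|_\infty\le K_3/\sqrt n$. Give the $k$-th new neuron the couplings $\sigma_tw(\zeta^k)$, where $\sigma_t=\eps_tn/n_t$. Then
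\[
H^{t+1}=H^t+\sigma_t\sum_{k\le n_t}w(\zeta^k)(\zeta^k)^\sT=H^t+\eps_t\cD w+F,
\]
where $F$ is centered conditionally on the past.

For a unit vector $u\in\R^p$, the variable $\ip{F_j}{u}$ is conditionally a sum of $n_t$ independent centered terms. Each has sub-Gaussian norm at most $C\sigma_tK_3/\sqrt n$, so the sum has sub-Gaussian norm at most $K_42^{t/2}\eps_t$. Let $s_t=\lceil\nu_04^{-t}p\rceil$ for a small constant $\nu_0$. Take a union bound over $j$, over the supports of size $s_t$, and over a $1/2$-net of the unit sphere on each support. With conditional probability at least $1-ne^{-s_t}$, the $s_t$ largest entries of every row of $F$ have Euclidean norm at most
\[
CK_4\,2^{t/2}\eps_t\sqrt{s_t\big(1+\log(p/s_t)\big)} .
\]
Let $F'$ keep these entries, and let $F''=F-F'$. If $\nu_0$ is small enough, independently of $t$ and $\eps_0$, then
\[
\max_j\av{F'_j}\le CK_4\,2^{-t/2}\eps_t\sqrt{\nu_0\big(1+\log(4^t/\nu_0)\big)}\le\delta\eps_t,\qquad\|F''\|_\infty\le K_52^t\eps_t .
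\]
By Corollary \ref{cor:rule}$(c)$, the first inequality of \eqref{eq:inv} holds at time $t+1$ with
\[
\kappa^{t+1}=\kappa^t-(K+K_52^t)\eps_t,\qquad V^{t+1}=\eps_tR+|F'| .
\]
The other two hold as well, because
\[
\av{V^{t+1}}\le2\delta\eps_t\le\eps_{t+1},\qquad\av{V^{t+1}_j}\le(\delta K_2+K+\delta)\eps_t\le3\delta K_2\eps_t\le K_2\eps_{t+1}.
\]
For $t<t_*$ we have $n_t\ge\lfloor\gamma n^{7/8}/2\rfloor$ and $s_t\ge c\nu_0n^{3/4}$. Hence all stages succeed with high probability.

\paragraph{Conclusion.} Since $\eps_{t_*}\le\eps_0/\sqrt n$, the row bound in \eqref{eq:inv} gives $\|V^{t_*}\|_\infty\le CK_2\eps_0$. The losses $\kappa^t-\kappa^{t+1}$ decay geometrically. So every stability of the core is at least $\kappa-K_6\eps_0$. The squared norm of each core row has increased by at most
\[
\sum_tn_t\sigma_t^2K_3^2/n=K_3^2\sum_t\eps_t^2\,n/n_t\le K_7\eps_0^2 .
\]
We choose $\eps_0$ so small that all core neurons have positive stabilities and normalized margin at least $\kappa-\eta/2$.

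With probability $1-o(1)$, the rows of all $N$ additional neurons lie in $\Gamma$. Attach each neuron that is still unused with the couplings $\tau w(\zeta)$, where $w$ is the rule for $V=0$. If $\tau>0$ is small enough, depending on the instance, the margin of the core remains at least $\kappa-\eta$.

The additional neurons are not connected to each other, and the normalized margin of a neuron does not change when its couplings are rescaled. By Corollary \ref{cor:rule}$(a)$, each of them has a nonzero row and margin at least $\kappa-\delta\ge\kappa-\eta$. The full coupling matrix is symmetric with zero diagonal, and therefore $\kappa_{n+N}(\Xi^+)\ge\kappa-\eta$. \qed

\end{document}
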